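\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tp}{\mathrm{top}}

\title{Characteristic measures without language stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B10, 37A35, 37A15}
\keywords{subshift, automorphism, characteristic measure, stationary measure}

\begin{document}

\begin{abstract}
A probability measure on a subshift is characteristic if every automorphism preserves it. Cyr and Kra proved that language stable subshifts have characteristic measures of maximal entropy. We give a short proof that replaces approximation by shifts of finite type with one application of the chain rule for entropy. The proof never uses language stability, and so the conclusion holds for every subshift over a finite alphabet. This answers a question of Frisch and Tamuz.
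\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$. The averaging argument of Krylov and Bogolioubov produces a $T$-invariant Borel probability measure on $X$, and one can ask for a measure that is also invariant under the group
$$
\Aut(X):=\{\psi\in\mathrm{Homeo}(X)\colon\psi T=T\psi\}.
$$
Frisch and Tamuz~\cite{FT} call such a measure {\em characteristic}. Averaging still works when $\Aut(X)$ is amenable, but some systems have no characteristic measure, among them the identity map of the Cantor set and certain minimal systems~\cite{FSZ}. Whether every subshift has one is~\cite[Question 1.3]{FT}.

Frisch and Tamuz settled the case of zero entropy. Cyr and Kra then treated a generic class of subshifts that includes many of positive entropy. A word is a {\em minimal forbidden word} of a subshift if it does not occur in the subshift while all of its proper subwords do. The subshift is {\em language stable} if the lengths of its minimal forbidden words avoid arbitrarily long intervals of positive integers.

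\begin{theorem}[{Cyr and Kra~\cite[Theorem 1.1 and Corollary 4.2]{CK}}]\label{thm:CK}
A language stable subshift has a characteristic measure, which can be chosen to have maximal entropy.
\end{theorem}

We know of three approaches to this theorem. Each works with the shifts of finite type $X_n\supseteq X$ obtained by forbidding the words of length at most $n$ that do not occur in $X$.
\begin{enumerate}
\item The original proof~\cite{CK} deduces from Parry's theorem~\cite{parry} that $X_n$ has finitely many ergodic measures of maximal entropy, and averages them. Language stability allows each automorphism of $X$ to be extended to suitable $X_n$, and a limit of the averages is characteristic.
\item Cyr, Kra, and Petite~\cite{CKP} use periodic points of the approximating shifts to treat factors of very well approximated subshifts. Coles, Cyr, Kra, and Pavlov~\cite[Theorem 1.1]{CCKP} use periodic points to treat period stable subshifts, which include the language stable ones. This is the simplest earlier route to existence that we know, but the resulting measure need not have maximal entropy.
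\item For mixing subshifts, \cite[Theorem 1.2]{CCKP} gives another proof, based on a quantitative form of the uniqueness of the measure of maximal entropy on $X_n$.
\end{enumerate}

Our proof takes place inside $X$. It needs no approximating shifts, no extension of block codes, no periodic points, and no Perron--Frobenius theory, and it gives existence and maximal entropy at once. Since the approximating shifts are gone, the hypothesis on them can be dropped as well.

\begin{theorem}\label{thm:main}
Every subshift over a finite alphabet has a characteristic measure of maximal entropy.
\end{theorem}

This contains Theorem~\ref{thm:CK} and answers the question of Frisch and Tamuz. The proof has two steps. Given finitely many automorphisms, the Krylov--Bogolioubov argument produces a measure that equals the average of its images under them. Lemma~\ref{lem:stationary} shows that such a measure is preserved by each of them. Otherwise, after $k$ randomly chosen automorphisms are applied, a word of length $O(k)$ would carry an amount of information about the choices that is linear in $k$. But automorphisms preserve entropy, and this leaves room for only $o(k)$.

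Several ideas are borrowed. Stationary measures and their entropy go back to Furstenberg~\cite{F63}. The number $\delta$ in our proof is a finite-window version of Furstenberg entropy, whose additivity along a random walk is classical (see also~\cite{KV}), and Lemma~\ref{lem:stationary} is a statement of the kind he called stiffness~\cite{F98}. Frisch and Tamuz~\cite{FT} play the finite range of automorphisms against the sublinear growth of the logarithm of the complexity of a zero entropy shift. We do the same with another sublinear quantity, the excess of block entropy over its linear part. The problem of finding a fixed point in the compact convex set of measures of maximal entropy is raised in~\cite[Section 4.1]{CKP}. To our knowledge, Lemma~\ref{lem:stationary} and Theorem~\ref{thm:main} are new.

\section{Preliminaries and Notation}\label{sec:background}

\subsection{Symbolic systems}
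Fix a finite alphabet $\A$, give $\A^{\Z}$ the product topology, and define the shift $\sigma$ by $(\sigma x)_i:=x_{i+1}$. A {\em subshift} is a nonempty closed set $X\subseteq\A^{\Z}$ with $\sigma X=X$, and $\Aut(X)$ is taken with respect to $T=\sigma$. For $x\in X$ and $n\geq0$, write
$$
\pi_n(x):=(x_{-n},\dots,x_n).
$$
Every $\psi\in\Aut(X)$ has a {\em range}, meaning an integer $R\geq1$ such that
\begin{equation}\label{eq:range}
\pi_n(\psi x)\text{ is a function of }\pi_{n+R}(x)\text{ for every }n\geq0.
\end{equation}
This is the Curtis--Hedlund--Lyndon Theorem~\cite{hedlund}: uniform continuity gives the case $n=0$, and commutation with $\sigma$ gives the rest. Any larger integer is also a range.

Let $\CM(X)$ be the set of $\sigma$-invariant Borel probability measures on $X$. It is nonempty, convex, and weak* compact, and each $\psi\in\Aut(X)$ acts on it by the continuous affine map $\mu\mapsto\psi_*\mu$.

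\subsection{Entropy of random variables}
For random variables taking finitely many values, $H(U)$ denotes the Shannon entropy of $U$, and $H(U\mid V)$ is the average entropy of the conditional law of $U$ given the value of $V$. The entropy $H(U)$ is a continuous concave function of the law of $U$, and the following rules hold (see~\cite[Chapter 2]{CT}).
\begin{enumerate}
\item[(H1)] $H(U_1,\dots,U_k\mid V)=\sum_{j=1}^kH(U_j\mid V,U_{j+1},\dots,U_k)$.
\item[(H2)] If $V'$ is a function of $V$, then $H(V')\leq H(V)$ and $H(U\mid V)\leq H(U\mid V')$.
\item[(H3)] $H(U)-H(U\mid V)=H(V)-H(V\mid U)$. This number is nonnegative, and it is zero exactly when $U$ and $V$ are independent.
\end{enumerate}

\subsection{Entropy of invariant measures}
For $\mu\in\CM(X)$, let $H_n(\mu)$ be the entropy of $\pi_n(x)$ when $x$ has law $\mu$. The entropy of a block is subadditive in its length, so the {\em entropy} of $\mu$ satisfies
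\begin{equation}\label{eq:entropy}
h(\mu):=\lim_{n\to\infty}\frac{H_n(\mu)}{2n+1}=\inf_{n\geq0}\frac{H_n(\mu)}{2n+1}.
\end{equation}
By~\eqref{eq:range} and (H2) we have $H_n(\psi_*\mu)\leq H_{n+R}(\mu)$, and hence $h(\psi_*\mu)\leq h(\mu)$. The same applies to $\psi^{-1}$, and so
\begin{equation}\label{eq:preserved}
h(\psi_*\mu)=h(\mu)\quad\text{for all }\psi\in\Aut(X).
\end{equation}
A {\em measure of maximal entropy} is a measure that maximizes $h$ on $\CM(X)$. By the Variational Principle~\cite[Theorem 8.6]{W}, this is the same as asking that $h(\mu)$ equal the topological entropy $h_{\tp}(X)$.

\section{Stationary measures and characteristic measures}\label{sec:main}

\subsection{Stationary measures are invariant}

\begin{lemma}\label{lem:stationary}
Let $X$ be a subshift and let $F\subseteq\Aut(X)$ be finite and nonempty. Suppose that $\mu\in\CM(X)$ is stationary for $F$, meaning that
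$$
\mu=\frac{1}{|F|}\sum_{\psi\in F}\psi_*\mu.
$$
Then $\psi_*\mu=\mu$ for every $\psi\in F$.
\end{lemma}

\begin{proof}
Choose $x^{(0)}\in X$ with law $\mu$ and $\psi_1,\psi_2,\dots$ uniformly from $F$, all independently, and set $x^{(j)}:=\psi_jx^{(j-1)}$. By stationarity and induction, for every $j\geq1$ the point $x^{(j)}$ has law $\mu$, and its law given $\psi_j=\psi$ is $\psi_*\mu$. Thus for fixed $n\geq0$, the number
$$
\delta:=H(\psi_j)-H\bigl(\psi_j\mid\pi_n(x^{(j)})\bigr)\geq0
$$
does not depend on $j$. It suffices to show that $\delta=0$. Indeed, $\pi_n(x^{(1)})$ is then independent of $\psi_1$ by (H3), so $\pi_n$ has the same law under each $\psi_*\mu$ as under $\mu$, and $n$ is arbitrary.

Let $R$ be a common range for the inverses of the elements of $F$. For $k\geq1$, put
$$
N:=n+kR,\qquad W:=\pi_N(x^{(k)}),\qquad\Psi:=(\psi_1,\dots,\psi_k).
$$
For $1\leq j\leq k$ we have $x^{(j)}=\psi_{j+1}^{-1}\cdots\psi_k^{-1}x^{(k)}$, so by~\eqref{eq:range} the word $\pi_n(x^{(j)})$ is a function of $(W,\psi_{j+1},\dots,\psi_k)$. By (H1), (H2), and the independence of the $\psi_j$,
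$$
H(\Psi\mid W)=\sum_{j=1}^kH(\psi_j\mid W,\psi_{j+1},\dots,\psi_k)
\leq\sum_{j=1}^kH\bigl(\psi_j\mid\pi_n(x^{(j)})\bigr)=H(\Psi)-k\delta.
$$
On the other hand, $H(W)=H_N(\mu)$. Given $\Psi$, the point $x^{(k)}$ has law $(\psi_k\cdots\psi_1)_*\mu$, which has entropy $h(\mu)$ by~\eqref{eq:preserved}. Hence $H(W\mid\Psi)\geq(2N+1)h(\mu)$ by~\eqref{eq:entropy}. Combining these facts with (H3) gives
\begin{equation}\label{eq:key}
k\delta\leq H(\Psi)-H(\Psi\mid W)=H(W)-H(W\mid\Psi)\leq H_N(\mu)-(2N+1)h(\mu).
\end{equation}
By~\eqref{eq:entropy}, the right side is $o(N)$, and hence $o(k)$, as $k\to\infty$. Therefore $\delta=0$.
\end{proof}

\subsection{Every subshift supports a characteristic measure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K\subseteq\CM(X)$ be the set of measures of maximal entropy. By~\eqref{eq:entropy}, $h$ is an infimum of continuous concave functions, so it is upper semicontinuous and concave. Thus $K$ is nonempty, compact, and convex. By~\eqref{eq:preserved}, it is $\Aut(X)$-invariant.

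For a finite nonempty set $F\subseteq\Aut(X)$, the map $P\nu:=\frac{1}{|F|}\sum_{\psi\in F}\psi_*\nu$ is continuous and affine, and it sends $K$ into $K$. Take any $\nu\in K$ and let $\mu\in K$ be a limit point of the averages $\nu_m:=\frac1m\sum_{i=0}^{m-1}P^i\nu$. Since $P\nu_m-\nu_m=\frac1m(P^m\nu-\nu)\to0$, we have $P\mu=\mu$. By Lemma~\ref{lem:stationary}, every element of $F$ preserves $\mu$.

The closed sets $\{\mu\in K\colon\psi_*\mu=\mu\}$, for $\psi\in\Aut(X)$, therefore have the finite intersection property. By compactness they have a common element, and this is a characteristic measure of maximal entropy.
\end{proof}

Theorem~\ref{thm:CK} is the special case in which $X$ is language stable. The last two paragraphs of the proof use only that $K$ is nonempty, compact, convex, and invariant, and they apply unchanged to a subgroup of $\Aut(X)$. So they also prove the following.

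\begin{corollary}\label{cor:fixed}
If $X$ is a subshift and $G$ is a subgroup of $\Aut(X)$, then every nonempty, compact, convex, $G$-invariant subset of $\CM(X)$ contains a $G$-invariant measure.
\end{corollary}

The argument depends on the fact that $k$ automorphisms from $F$ can be undone on a fixed window by reading $O(k)$ symbols from a finite alphabet. This is why it does not apply to the identity map of the Cantor set. For a $\Z^d$-subshift with $d\geq2$, the analog of~\eqref{eq:key} gives only $k\delta=o(k^d)$, and we make no claim in that setting.

\end{document}
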